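\documentclass[11pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3.25cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}

\title{The symplectic Hadamard theorem for convex exhaustions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53D05, 53C20}

\begin{document}

\begin{abstract}
We show that a complete almost K\"ahler manifold with a strictly convex exhaustion function is symplectomorphic to standard $\R^{2n}$. No curvature bound or growth condition is assumed. This extends the symplectic Hadamard theorem to manifolds without focal points and to open manifolds of positive curvature. We also show that the symplectic Hadamard theorem fails for tame almost complex structures in every dimension $4m\ge 8$.
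\end{abstract}

\maketitle

\section{Introduction}

Two classical theorems recognize Euclidean space from the sign of the curvature. By Hadamard's theorem, a complete simply connected manifold of nonpositive curvature is diffeomorphic to $\R^n$. By the Gromoll--Meyer theorem \cite{GM}, so is a complete open manifold of positive curvature. Greene and Wu \cite{GW} traced the two to a common cause: in both cases there is a smooth \emph{exhaustion} (a proper function bounded below) that is \emph{strictly convex} (its Hessian is positive definite).

The first theorem has a symplectic counterpart. Let $(M,\omega,J,g)$ be \emph{almost K\"ahler}, so that $\omega$ is symplectic, $J$ is an almost complex structure, and $g(u,v)=\omega(u,Jv)$ is a Riemannian metric. If $M$ is simply connected and $g$ is complete and nonpositively curved, then $(M,\omega)$ is standard. This is due to McDuff \cite{McD} when $J$ is integrable, and in general to Cristofaro-Gardiner \cite{CG}, who thereby settled \cite[Prob.~51]{MS}. This suggests the following.

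\begin{question}
Is convexity, with no information on the curvature, enough to force an almost K\"ahler manifold to be symplectically standard?
\end{question}

Our main result says that it is. All manifolds below are connected and all functions are smooth.

\begin{thm}\label{thm:main}
Let $(M,\omega,J,g)$ be a complete almost K\"ahler manifold of dimension $2n$ that admits a strictly convex exhaustion. Then $(M,\omega)$ is symplectomorphic to $(\R^{2n},\omega_{std})$.

If $J$ is integrable, it suffices to have a convex exhaustion with exactly one minimum point.
\end{thm}

\begin{cor}\label{cor:main}
A complete almost K\"ahler manifold $(M,\omega,J,g)$ is symplectomorphic to $(\R^{2n},\omega_{std})$ in each of the following cases.
\begin{enumerate}[(a)]
\item $M$ is noncompact and has positive sectional curvature.
\item $M$ is simply connected and has no focal points. It is enough that, for one point $p$, every nonzero Jacobi field $Y$ with $Y(0)=0$ along a geodesic issuing from $p$ satisfies $(|Y|^2)'(t)>0$ for $t>0$.
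\item $M$ is simply connected, and for one point $p$ and every unit speed geodesic $\gamma$ issuing from $p$, the planes containing $\dot\gamma(t)$ have curvature at most $1/(4t^2)$.
\end{enumerate}
\end{cor}

Each of (b) and (c) contains the theorems of \cite{McD,CG}, and the constant $1/4$ in (c) is optimal. Part (a) is a symplectic Gromoll--Meyer theorem. It appears to be new even for K\"ahler metrics, where particular examples were treated by Loi and Zedda \cite{LZ}.

The method needs convexity only near infinity, and no hypothesis on the fundamental group. It gives a Riemannian characterization of symplectic convexity in the sense of Eliashberg and Gromov \cite{EG}, in the complete finite type case.

\begin{thm}\label{thm:liouville}
An open symplectic manifold $(M,\omega)$ is the completion of a Liouville domain if and only if $\omega$ is exact and $M$ admits a complete compatible metric together with an exhaustion that is strictly convex outside a compact set.
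\end{thm}

One might hope to weaken compatibility as well. Recall that $\omega$ \emph{tames} $J$ if $\omega(v,Jv)>0$ for all $v\neq0$. Such a $J$ still defines a metric
\[ g_J(u,v)=\tfrac12\big(\omega(u,Jv)+\omega(v,Ju)\big). \]
Here the symplectic Hadamard theorem is false.

\begin{thm}\label{thm:tame}
For every $m\ge2$ there are a symplectic form $\omega$ on $\R^{4m}$ and an $\omega$-tame almost complex structure $J$ such that $g_J$ is complete with sectional curvature at most $-1$, but $(\R^{4m},\omega)$ does not embed symplectically in $(\R^{4m},\omega_{std})$.
\end{thm}

The appendix shows that convexity in Theorem~\ref{thm:main} cannot be replaced by plurisubharmonicity, or by the existence of a pole. We leave three cases open: metrics that merely have no conjugate points, weakly convex exhaustions when $J$ is not integrable, and tame structures in dimensions $4$ and $4m+2\ge6$.

\subsection{On earlier work and the method}

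The proofs in \cite{McD,CG} compare $\omega$ with the Levi form of the squared distance by Moser's trick. They use curvature twice: to bound the Levi form below by a multiple of $\omega$, and to find primitives of linear growth, so that the Moser flow exists. Neither estimate is available to us. For other noncompact Moser arguments under growth hypotheses see \cite{CPT,HS}, and for an almost K\"ahler version of the Cheeger--Gromoll splitting theorem see \cite{NNP}.

We keep McDuff's plan and the identity \eqref{eqn:levi}, which is the key to \cite{CG} and is implicit in \cite{HL}. The new step replaces the growth estimates. The downward gradient flow of a convex function does not increase lengths, as in Sharafutdinov's retraction \cite{Sh}. Pulling back by this flow and averaging, we can cut off certain one-forms with an arbitrarily small loss of positivity (Lemma~\ref{lem:key}). The Moser flows can then be trapped between compact hypersurfaces, a device familiar from the theory of Liouville homotopies \cite{EG,CE}. Adding a large multiple of the contact form to a primitive, as in \S\ref{sec:liouville}, goes back to Eliashberg \cite{El}.

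Theorem~\ref{thm:tame} starts from the exotic symplectic forms of Seidel and Smith \cite{SS}. It uses a known way of making curvature negative, by a rapidly growing conformal factor; see for example \cite{Yu}. The point is to keep that factor bounded.

\subsection{On AI use}

This note was written by an AI system and has not been refereed.

\section{The proof}

\subsection{Convex functions and their flows}

Let $(M,\omega,J,g)$ be a complete almost K\"ahler manifold. For a two-form $\sigma$ write $\sigma[v]=\sigma(v,Jv)$, and let $\|\sigma\|$ be the supremum of $|\sigma(v,w)|$ over all pairs of unit vectors at all points. Thus $\omega[v]=|v|^2$ and $\|\omega\|=1$. The two-forms taming $J$ are nondegenerate and form a convex set.

For a function $u$ put $d^cu=-du\circ J=\iota_{\nabla u}\omega$. Then
\begin{equation}\label{eqn:levi}
dd^cu[v]=\Hess u(v,v)+\Hess u(Jv,Jv).
\end{equation}
We recall the reason from \cite{CG}. With $X=\nabla u$ we have $dd^cu=\mathcal L_X\omega$, and
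\[ (\mathcal L_X\omega)[v]=g((\nabla_XJ)v,Jv)+g(\nabla_vX,v)+g(\nabla_{Jv}X,Jv). \]
The first term vanishes because $J$ is orthogonal.

Until the end of \S\ref{sec:liouville}, fix an exhaustion $f$ and a number $c_0\ge\min f$ such that
\[ \Hess f\ge0\quad\text{on }\{f>c_0\}. \]
Write $W_c=\{f\le c\}$, $\alpha=d^cf$ and $\Omega=d\alpha$. There are no critical points in $\{f>c_0\}$: along a geodesic leaving such a point $f$ would be nondecreasing, so no such geodesic could reach $W_{c_0}$. For any function $H$ of one variable,
\begin{equation}\label{eqn:chain}
d\big(H(f)\alpha\big)[v]=H'(f)\big(df(v)^2+df(Jv)^2\big)+H(f)\,\Omega[v],
\end{equation}
and $\Omega[v]\ge0$ on $\{f>c_0\}$ by \eqref{eqn:levi}. Call $H$ \emph{admissible} if it is nondecreasing and vanishes on a neighborhood of $(-\infty,c_0]$. In that case $\omega+d(H(f)\alpha)$ tames $J$.

Given $c>c_0$, choose $h\colon\R\to\R$ with $h=0$ on $(-\infty,c]$ and $h',h''>0$ on $(c,\infty)$. Put $u_c=h(f)$, and let $F^c_t$ be the flow of $-\nabla u_c$. This flow does not increase $f$, so it is defined for all $t\ge0$.

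\begin{lemma}\label{lem:flow}
The flow $F_t=F^c_t$ has the following properties.
\begin{enumerate}[(i)]
\item $F_t$ is the identity on $W_c$, and any compact set is mapped into $W_{c+1}$ for large $t$.
\item $|dF_t(v)|\le|v|$ for all $v$ and all $t\ge 0$. The inequality is strict if $t>0$, $v$ is based in $\{f>c\}$, and $df(v)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The field $\nabla u_c$ vanishes on $W_c$, and $f$ decreases at a definite rate on each compact shell $\{c+1\le f\le c'\}$. This gives (i). For (ii), the vector $v_t=dF_t(v)$ satisfies
\[ \tfrac{d}{dt}|v_t|^2=-2\Hess u_c(v_t,v_t)=-2h''df(v_t)^2-2h'\Hess f(v_t,v_t)\le0 . \]
Under the extra hypotheses this derivative is negative at $t=0$.
\end{proof}

\subsection{The key estimate}

The following lemma assumes nothing about the size of the form $\gamma$ itself.

\begin{lemma}\label{lem:key}
Let $\gamma$ be a one-form on $M$ with $\|d\gamma\|<\infty$ and $d\gamma[v]\ge0$ for all $v$. For all $b\in\R$ and $\varepsilon>0$ there is a compactly supported one-form $\nu$ such that $\nu=\gamma$ on $W_b$ and
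\[ d\nu[v]\ge-\varepsilon|v|^2\quad\text{for all }v\in TM. \]
\end{lemma}

\begin{proof}
Put $B=\|d\gamma\|$. We first cut off with a bounded loss. Given $c>c_0$, let $D=\max_{W_{c+1}}|\gamma|$. Since $g$ is complete, there is a compactly supported $\chi\colon M\to[0,1]$ with $\chi=1$ on $W_c$ and $|d\chi|\le1/(D+1)$. Choose $t$ so large that $F^c_t(\supp\chi)\subset W_{c+1}$, and set
\[ \gamma_c=\chi\cdot(F^c_t)^*\gamma . \]
This form has compact support and equals $\gamma$ on $W_c$. By Lemma~\ref{lem:flow} we have $|(F^c_t)^*\gamma|\le D$ on $\supp\chi$, and $\|(F^c_t)^*d\gamma\|\le B$. Hence $\|d\gamma_c\|\le B+1$.

Now we average. Take $N>(B+1)/\varepsilon$, and choose $\max(b,c_0)<b_1<\dots<b_N$ inductively so that $\supp\gamma_{b_k}\subset\{f<b_{k+1}\}$. Let
\[ \nu=\frac1N\sum_{k=1}^N\gamma_{b_k}. \]
Then $\nu=\gamma$ on $W_b$. Near any given point, each of the forms $\gamma_{b_k}$, with at most one exception, equals either $\gamma$ or $0$. So at most one summand contributes negatively to $d\nu[v]$, and $d\nu[v]\ge-(B+1)|v|^2/N$.
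\end{proof}

We use this to switch off the deformation $H(f)\alpha$ without losing tameness.

\begin{lemma}\label{lem:shell}
Let $H$ be admissible, $\theta=H(f)\alpha$, and $a>c_0$. There is a one-form $\eta$ with compact support in $\{f>a\}$ such that $\eta=\theta$ near $\{f=a+1\}$ and $\omega+d\eta$ tames $J$.
\end{lemma}

\begin{proof}
Choose $\psi\colon\R\to[0,1]$ supported in $(a,a+4)$, nondecreasing on $(-\infty,a+3]$, and equal to $1$ on $[a+\frac12,a+3]$. Put $\eta_0=\psi(f)\theta$. By \eqref{eqn:chain}, $d\eta_0[v]\ge0$ outside the compact shell $S=\{a+3\le f\le a+4\}$. On $S$ we have
\[ d\eta_0[v]\ge-C\big(df(v)^2+df(Jv)^2\big) \]
for some constant $C$.

To make up for this loss, take $c=a+2$ and $F_t=F^c_t$, and define
\[ \gamma=\int_0^1F_t^*(d^cu_c)\,dt . \]
This form vanishes on $W_{a+2}$. Since $\frac{d}{dt}F_t^*\omega=-F_t^*dd^cu_c$, we have $d\gamma=\omega-F_1^*\omega$. So Lemma~\ref{lem:flow} gives $\|d\gamma\|\le2$ and
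\[ d\gamma[v]\ge|v|^2-|dF_1(v)|\,|dF_1(Jv)|\ge0 . \]
Over $S$, the last inequality is strict unless $df(v)=df(Jv)=0$. Hence the open sets
\[ \Big\{v:\ A\,d\gamma[v]+\tfrac12>C\big(df(v)^2+df(Jv)^2\big)\Big\},\qquad A>0, \]
increase with $A$ and cover the unit sphere bundle over $S$. By compactness, one of them contains this bundle. Fix such an $A$.

Let $\nu$ be given by Lemma~\ref{lem:key} for $\gamma$, with $b=a+4$ and $\varepsilon=1/(2A)$, and set $\eta=\eta_0+A\nu$. On $S$ we have $d\nu=d\gamma$, so $(\omega+d\eta)[v]\ge\frac12|v|^2$ by the choice of $A$. Off $S$ the same bound holds by the choice of $\varepsilon$. Finally $\nu=0$ on $W_{a+2}$, which gives the other assertions.
\end{proof}

\subsection{Moser deformation}

\begin{prop}\label{prop:moser}
For every admissible $H$, the manifold $(M,\omega)$ is symplectomorphic to $(M,\omega+d\theta)$, where $\theta=H(f)\alpha$.
\end{prop}

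\begin{proof}
Choose $c_0<a_1<a_2<\cdots$ inductively as follows. Let $\eta_k$ be given by Lemma~\ref{lem:shell} with $a=a_k$, and then take $a_{k+1}>a_k+2$ so large that $\supp\eta_k\subset\{f<a_{k+1}\}$. The supports of the $\eta_k$ are disjoint and locally finite. Thus $\eta=\sum_k\eta_k$ is smooth and $\omega+d\eta$ tames $J$. Moreover, for every $k$,
\[ \eta=0\ \text{ near }\{f=a_k\},\qquad \theta-\eta=0\ \text{ near }\{f=a_k+1\}. \]

The linear paths from $\omega$ to $\omega+d\eta$, and from $\omega+d\eta$ to $\omega+d\theta$, consist of closed forms taming $J$, hence of symplectic forms. Their Moser vector fields are dual to $-\eta$ and to $\eta-\theta$ respectively. The first vanishes near every level $\{f=a_k\}$, and the second near every level $\{f=a_k+1\}$. So in each case every trajectory stays in a compact sublevel set, in both time directions. The two flows are therefore diffeomorphisms of $M$, and we compose their time one maps.
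\end{proof}

\subsection{The Liouville manifold}\label{sec:liouville}

Suppose now that $\omega=d\lambda$. For admissible $H$ put
\[ \beta=\lambda+H(f)\alpha, \]
and define the Liouville field $Z$ by $\iota_Zd\beta=\beta$.

On $\{f>c_0\}$, for each constant $s\ge0$, define a vector field $\ell_s$ by
\[ \iota_{\ell_s}(\omega+s\Omega)=-df. \]
Evaluating on $\ell_s$ and on $J\ell_s$ gives $df(\ell_s)=0$ and
\begin{equation}\label{eqn:ell}
\alpha(\ell_s)=|\ell_s|^2+s\,\Omega[\ell_s]>0 .
\end{equation}
At a given point take $s=H(f)$. Since $d\beta=\omega+s\Omega+H'df\wedge\alpha$ there, we get $\iota_{\ell_s}d\beta=-(1+H'\alpha(\ell_s))\,df$. Evaluating this on $Z$ yields
\begin{equation}\label{eqn:Z}
df(Z)=\frac{\lambda(\ell_s)+s\,\alpha(\ell_s)}{1+H'(f)\,\alpha(\ell_s)},\qquad s=H(f).
\end{equation}

\begin{prop}\label{prop:liouville}
Assume that $\Hess f>0$ on $\{f>c_0\}$, or that $J$ is integrable. For any $c_1>c_0$ there is an admissible $H$ such that $0<df(Z)\le2$ on $\{f\ge c_1\}$. Consequently $Z$ is complete, and $(M,\beta)$ is the completion of the Liouville domain $(W_{c_1},\beta)$.
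\end{prop}

\begin{proof}
On each compact subset of $\{f>c_0\}$ there is a constant $C$ such that
\[ |\iota_v\Omega|^2\le C\,\Omega[v]\quad\text{for all }v. \]
In the strictly convex case this follows from \eqref{eqn:levi}. In the integrable case $\Omega(\cdot,J\cdot)$ is symmetric and nonnegative, and it follows from the Cauchy--Schwarz inequality.

On such a compact set, the definition of $\ell_s$ and \eqref{eqn:ell} give
\[ |df|\le|\ell_s|+s\sqrt{C\,\Omega[\ell_s]}\le\big(1+\sqrt{Cs}\big)\sqrt{\alpha(\ell_s)}. \]
Therefore
\[ |\lambda(\ell_s)|\le|\lambda|\sqrt{\alpha(\ell_s)}\le\frac{|\lambda|\,(1+\sqrt{Cs})}{|df|}\,\alpha(\ell_s), \]
and the right side is less than $s\,\alpha(\ell_s)$ for large $s$. So there is a locally bounded positive function $s_0$ on $[c_1,\infty)$ such that $|\lambda(\ell_s)|<s\,\alpha(\ell_s)$ on $\{f=c\}$ whenever $s\ge s_0(c)$.

Choose an admissible $H$ with $H\ge s_0$ and $H'\ge H$ on $[c_1,\infty)$; for instance, $e^c$ times a sufficiently large admissible function of $c$. Then \eqref{eqn:Z} gives $0<df(Z)\le2H/H'\le2$ on $\{f\ge c_1\}$. The upper bound and the lower bound make $Z$ complete in forward and backward time respectively. The lower bound also shows that the flow of $Z$ identifies $\{f\ge c_1\}$ with $\{f=c_1\}\times[0,\infty)$.
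\end{proof}

\subsection{The rest of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Under either hypothesis, the given exhaustion $f$ is convex and has a single minimum point $p$. We may assume $f(p)=0$.

We first normalize $f$ near $p$. Choose Darboux coordinates $z=(x,y)$ centered at $p$ in which $J_p$ is the standard complex structure. Put
\[ q=\tfrac14|z|^2,\qquad\lambda_0=\tfrac12\sum(x_i\,dy_i-y_i\,dx_i). \]
The function $q$ is strictly convex on a small closed coordinate ball $U$. Choose $\delta>0$ so that $q_\delta=\delta(1+q)$ is less than $f$ on $\partial U$. On $U$, replace $f$ by the regularized maximum
\[ \tfrac12\big(f+q_\delta+\mu(f-q_\delta)\big), \]
where $\mu$ is smooth and convex and $\mu(t)=|t|$ outside a sufficiently small interval. The new function equals $f$ near $\partial U$ and $q_\delta$ near $p$. Its Hessian is at least a convex combination of those of $f$ and $q_\delta$. So it is convex, and strictly convex if $f$ was.

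After an affine rescaling we may thus assume that $f=q$ near $p$. By convexity $p$ is the only critical point. In particular $M$ is contractible, so $\omega$ has a primitive $\lambda$. After adding an exact form we may assume $\lambda=\lambda_0$ near $p$. We take $c_0=0$.

Near $p$ we have $\alpha=\lambda_0+O(|z|^2)$ and $\Omega=\omega+O(|z|)$. Define $X$ by $\iota_X\omega=-dq$, so that $\lambda_0(X)=q$. The vector $(1+s)\ell_s$ is dual to $-dq$ under the form $\omega+\frac{s}{1+s}(\Omega-\omega)$. Hence, uniformly in $s\ge0$,
\[ (1+s)\ell_s=X+O(|z|^2),\qquad(1+s)\lambda(\ell_s)=q+O(|z|^3). \]
So there is $c_1>0$ such that $\lambda(\ell_s)>0$ on $\{0<f\le c_1\}$ for all $s\ge0$.

Take $H$ from Proposition~\ref{prop:liouville} for this $c_1$. Together with \eqref{eqn:ell} and \eqref{eqn:Z}, that proposition shows that $Z$ is complete and that $df(Z)>0$ on all of $M\setminus\{p\}$. Thus every backward trajectory of the flow $\phi_t$ of $Z$ converges to $p$. Near $p$ we have $\beta=\lambda_0$, so $Z$ is the radial field $z/2$ there. Identifying a neighborhood of $p$ with a ball in $\R^{2n}$ by our coordinates, we see that
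\[ \Phi(z)=\phi_t(e^{-t/2}z),\qquad t\gg0, \]
is independent of $t$ and defines a diffeomorphism $\Phi\colon\R^{2n}\to M$. Since $\phi_t^*\beta=e^t\beta$, we have $\Phi^*\beta=\lambda_0$. So $(M,d\beta)$ is standard. By Proposition~\ref{prop:moser} it is symplectomorphic to $(M,\omega)$.
\end{proof}

\begin{remark}
Suppose a compact Lie group preserves $\omega$, $J$ and $f$. (A strictly convex exhaustion can always be made invariant by averaging.) Then the Darboux chart can be chosen equivariant, and $\lambda$ and the cutoffs $\chi$ can be chosen invariant. Everything else above is then invariant too, so the symplectomorphism conjugates the action to the linear action on $T_pM$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:liouville}]
If $\omega$ is exact and $f$ is strictly convex outside a compact set, take $c_0$ large and apply Propositions~\ref{prop:liouville} and~\ref{prop:moser}. The converse follows from Lemma~\ref{lem:end} below: there $\Hess e^\rho\ge e^\rho g_0$ outside a compact set.
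\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In case (a), a smooth strictly convex exhaustion exists by \cite[Thm.~1(a)]{GW}.

In case (b), $\exp_p$ is a local diffeomorphism. It is therefore a covering, and hence a diffeomorphism. Let $r$ be the distance to $p$. For a Jacobi field with $Y(0)=0$ along a unit speed geodesic from $p$,
\[ \Hess(r^2)(Y(t),Y(t))=t\,(|Y|^2)'(t). \]
Every tangent vector away from $p$ is such a $Y(t)$, and $\Hess(r^2)=2g$ at $p$. So $r^2$ is strictly convex.

In case (c), let $Y$ be a nonzero normal Jacobi field with $Y(0)=0$, and put $y=|Y|$. As long as $y>0$ we have $y''\ge-y/(4t^2)$. So $\sqrt t\,y'-y/(2\sqrt t)$ is nondecreasing, and it tends to $0$ as $t\to0$. Hence $y'\ge y/(2t)>0$ for all $t>0$. The tangential part of a Jacobi field vanishing at $0$ is linear in $t$, so the hypothesis of (b) holds.
\end{proof}

\section{The tame case}

\subsection{A metric on the cylindrical end}

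Let $(M,\omega)$ be the completion of a Liouville domain. Write its end as $[\rho_0,\infty)\times\Sigma$, with $\omega=d(e^{2\rho}\zeta)$ for a contact form $\zeta$ on $\Sigma$. Extend $\rho$ smoothly to $M$, with $\rho<\rho_0$ off the end.

\begin{lemma}\label{lem:end}
There is a compatible almost complex structure $I$ whose metric $g_0$ is complete and, outside a compact set, satisfies
\[ |d\rho|=1,\qquad\Hess\rho\ge g_0-d\rho^2,\qquad K_{g_0}\le-\tfrac12, \]
where $K$ denotes sectional curvature.
\end{lemma}

\begin{proof}
Choose a $d\zeta$-compatible complex structure on $\xi=\ker\zeta$. Let $g_\xi$ be its metric, extended by zero on the Reeb field $R$. On the end,
\[ \omega=d\rho\wedge2e^{2\rho}\zeta+e^{2\rho}d\zeta, \]
so the asymptotically complex hyperbolic metric
\[ g_0=d\rho^2+4e^{4\rho}\zeta^2+e^{2\rho}g_\xi \]
is compatible with $\omega$. Extend it to a compatible metric on $M$. It is complete, and on the end $|d\rho|=1$ and $\Hess\rho=8e^{4\rho}\zeta^2+e^{2\rho}g_\xi\ge g_0-d\rho^2$.

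For the curvature, let $e_i$ be a local orthonormal frame of $\xi$ over $\Sigma$ with $e_{2k}=Ie_{2k-1}$, so that the $d\zeta(e_i,e_j)$ are constants. The $g_0$-orthonormal frame $E_0=\partial_\rho$, $E_*=\frac12e^{-2\rho}R$, $E_i=e^{-\rho}e_i$ has brackets
\begin{gather*}
[E_0,E_*]=-2E_*,\qquad[E_0,E_i]=-E_i,\qquad[E_*,E_i]=O(e^{-2\rho}),\\
[E_i,E_j]=-2\,d\zeta(e_i,e_j)E_*+O(e^{-\rho}).
\end{gather*}
The coefficients of the error terms are $e^{-2\rho}$ or $e^{-\rho}$ times functions on $\Sigma$, so their derivatives along the frame also tend to zero. In an orthonormal frame, the curvature tensor is a universal polynomial in the structure functions and their first derivatives. It therefore converges, uniformly as $\rho\to\infty$, to the curvature of the left invariant metric whose structure constants are those above without the error terms. That metric is complex hyperbolic space in horospherical coordinates, whose sectional curvatures lie in $[-4,-1]$.
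\end{proof}

\subsection{A bounded conformal change}

\begin{prop}\label{prop:tame}
Let $(M,\omega)$ be the completion of a Liouville domain diffeomorphic to the closed ball of dimension $4m$. Then there is an $\omega$-tame $J$ such that $g_J$ is complete and $K_{g_J}\le-1$.
\end{prop}

\begin{proof}
Since the domain is a ball, we may extend $\rho$ so that its only critical point is a nondegenerate minimum. After shifting $\rho$ and rescaling $\zeta$, we may assume $\min\rho=0$. Take $I$ and $g_0$ from Lemma~\ref{lem:end}, and choose $\rho_1$ so that its conclusions hold on $\{\rho\ge\rho_1\}$.

We look for a metric $g=e^{2\varphi}g_0$, where $\varphi$ is a function of $\rho$ with derivative $y>0$. For a plane $P$ with $g_0$-orthonormal basis $v,w$, put
\[ \tau=d\rho(v)^2+d\rho(w)^2\in[0,|d\rho|^2],\qquad T=\Hess\rho(v,v)+\Hess\rho(w,w), \]
all computed with $g_0$. The standard formula for a conformal change reads
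\begin{equation}\label{eqn:conf}
e^{2\varphi}K_g(P)=K_{g_0}(P)-yT-y'\tau-y^2\big(|d\rho|^2-\tau\big).
\end{equation}

On $[0,\rho_1]$ take $y=Le^{L\rho}$ with $L$ large. Then $y'=Ly$ and $y^2\ge Ly$, so \eqref{eqn:conf} is at most $K_{g_0}(P)-y(T+L|d\rho|^2)$. Near the minimum of $\rho$, the quantity $T$ is bounded below by some $\delta>0$. On the rest of the compact set $\{\rho\le\rho_1\}$, the quantity $|d\rho|$ is bounded away from zero. So for large $L$ we have $T+L|d\rho|^2\ge\delta$ throughout $\{\rho\le\rho_1\}$. There \eqref{eqn:conf} is at most $K_{g_0}(P)-L\delta$, which is at most $-\frac12$ for large $L$.

Extend $y$ smoothly to $[0,\infty)$ so that $y'/y\ge-1$, with equality for large $\rho$. On $\{\rho\ge\rho_1\}$ we have $T\ge2-\tau\ge\tau$. So there \eqref{eqn:conf} is at most $-\frac12-(y+y')\tau\le-\frac12$. Since $y$ decays exponentially, $\varphi$ is bounded, and we choose the constant of integration so that $\varphi\le-1$. Then $g$ is complete and $K_g\le-e^2/2<-1$.

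It remains to realize $g$ by a tame structure. As $M$ is contractible, $(TM,I,g_0)$ is a trivial Hermitian bundle, and its complex rank $2m$ is even. So there is a $g_0$-orthogonal endomorphism $Q$ with $Q^2=-1$ and $QI=-IQ$. Define
\[ J=e^{2\varphi}I+\sqrt{1-e^{4\varphi}}\;Q . \]
Then $J^2=-1$, and
\[ \omega(v,Jw)=g_0(Iv,Jw)=g(v,w)-\sqrt{1-e^{4\varphi}}\;g_0(v,IQw). \]
The endomorphism $IQ$ is skew-adjoint. Hence $J$ is tame and $g_J=g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
Let $V$ be Ramanujam's contractible affine surface. Seidel and Smith \cite[Thm.~1]{SS} give $V^m$ a Stein structure of finite type that does not embed symplectically in any subcritical Stein manifold, and in particular not in standard $\R^{4m}$. By \cite[Lem.~3]{SS}, a sublevel set $W$ containing all the critical points in its interior does not embed in standard $\R^{4m}$ either.

The Stein domain $W$ is contractible. It is obtained from a collar of $\partial W$ by attaching handles of index at least $2m\ge4$, so $\partial W$ is simply connected. By the $h$-cobordism theorem $W$ is diffeomorphic to a ball. Now apply Proposition~\ref{prop:tame} to the completion of $W$.
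\end{proof}

\section{Appendix: two examples}

\begin{example}[Plurisubharmonicity and a pole are not enough]
Let $b(t)=1-1/\log(e+t)$, and let $P$ be a primitive of the smooth positive function $b(t)/t$ on $[0,\infty)$. Since $b'>0$, the form $dd^cP(|z|^2)$ is a $U(n)$-invariant K\"ahler form on $\C^n$. A ray from the origin has length proportional to $\int_0^\infty\sqrt{b'(t)/t}\,dt=\infty$. So the metric is complete and the origin is a pole. Also $|z|^2$ is a strictly plurisubharmonic exhaustion with one critical point. But the ball $\{|z|^2\le t\}$ has volume proportional to $b(t)^n<1$. The total volume is finite, so the manifold is not symplectically standard.
\end{example}

\begin{example}[The constant $1/4$ is optimal]
Let $\kappa>1/4$. Choose a smooth function $k$ with $0\le k(t)\le\kappa/t^2$ that vanishes near $0$ and equals $\kappa/t^2$ for large $t$. The solution of $j''+kj=0$ with $j(0)=0$ and $j'(0)=1$ oscillates. So there is $t_1$, before the first positive zero of $j$, with $j'(t_1)<0$.

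Set $u=j'/j$ on $(0,t_1]$, and continue $u$ by the equation $u'=-\chi\,(u^2+k)$. Here $\chi$ is a cutoff that equals $1$ up to $t_1$ and drops to $0$ shortly afterwards. Then $u$ is eventually a negative constant. Define $G$ by $G'/G=u$ and $G=j$ on $(0,t_1]$. The metric $dt^2+G(t)^2d\vartheta^2$ on the plane is smooth and complete, and its curvature is
\[ -u'-u^2=\chi k-(1-\chi)u^2\le\kappa/t^2 . \]
Since $G$ decays exponentially, the area is finite. So Corollary~\ref{cor:main}(c) fails with $\kappa$ in place of $1/4$, already for $n=1$.
\end{example}

\end{document}
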